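\documentclass{amsproc}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Self-equivalences and strongly inflexible manifolds]{Algebraic groups of self-homotopy equivalences and strongly inflexible manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The groups of self-homotopy equivalences of elliptic rational spaces are shown to be exactly the groups of rational points of linear algebraic groups. Each of them is realized by rationalizations of strongly inflexible manifolds of arbitrarily high connectivity. We prove that a simply connected closed manifold is strongly inflexible if and only if its rationalization is inflexible, and that $k$-connected strongly inflexible manifolds exist precisely in the dimensions $m\geq 4k+4$. This settles, in every degree, a question of Gromov on finite functorial seminorms.
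\end{abstract}

\maketitle

\specialsection*{Introduction}

Kahn's realizability problem \cite{Ka} asks which groups occur as the group $\E(X)$ of self-homotopy equivalences of a simply connected space. Starting from a rigid Sullivan algebra of Arkowitz and Lupton \cite{AL}, Costoya and Viruel realized all finite groups by elliptic rational spaces \cite{CV1}, and later a class of orthogonal groups \cite{CV2}. Costoya, M\'endez and Viruel proved that, for every $n\geq1$, every finite group is $\E(M_\Q)$ for a $(30n+17)$-connected inflexible manifold $M$ \cite[Theorem 3.1]{CMeV}. Recently Bai, Liu and Yang \cite{BLY}, correcting work of Benkhalifa \cite{Be}, realized every group by a highly connected localized complex, which they can take to be finite when the group is finite. For finite complexes there is a restriction: by Sullivan and Wilkerson \cite{Su,Wi}, $\E(X_\Q)$ is then the group of rational points of a linear algebraic group.

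A closed, connected and oriented manifold $M$ is \emph{inflexible} if its self-maps have degree $0$ or $\pm1$. It is \emph{strongly inflexible} if, for each such manifold $N$ of the same dimension, the maps $N\to M$ have only finitely many degrees. Gromov asked whether all functorial seminorms on singular homology are trivial on simply connected spaces \cite[5.35, Remark (b)]{Gr}. Crowley and L\"oh \cite{CL} answered in the negative for seminorms that may take the value $\infty$, and constructed simply connected inflexible manifolds of dimension as low as $64$. For finite seminorms they reduced the question to the existence of simply connected strongly inflexible manifolds, and left it open in all degrees $\geq7$. Costoya, Mu\~noz and Viruel conjectured that such manifolds do not exist \cite[Conjecture 1.1]{CMuV}.

We prove the following results.
\begin{itemize}
\item[(i)] The Sullivan--Wilkerson restriction is the only one. For every linear algebraic group $G$ over $\Q$ and every $k$, there is a $k$-connected, rationally elliptic, strongly inflexible manifold $M$ with $\E(M_\Q)\cong G(\Q)$.
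\item[(ii)] A simply connected closed manifold $M$ is strongly inflexible if and only if all self-maps of $M_\Q$ have degree $0$ or $\pm1$.
\item[(iii)] For $k\geq1$, there is a $k$-connected strongly inflexible manifold of dimension $m>0$ if and only if $m\geq4k+4$. The same holds for inflexible manifolds.
\end{itemize}
Thus (i) extends the theorem of \cite{CMeV} to the largest possible class of groups and strengthens its conclusion, while (iii) replaces dimensions that grow quadratically with the connectivity by the exact range. The dimensions in (i) depend on $G$, and we do not claim that they are optimal.

The reader should be warned that (ii) not only disproves the conjecture in \cite{CMuV}. It also contradicts the assertion made there that the examples of \cite{AL,CV1,CMeV,CL} are not strongly inflexible. We explain in Remark \ref{rem:conflict} why the argument for that assertion cannot work.

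In Section \ref{sec:real} we attach highly connected elliptic algebras to a linear algebraic group (see Definition \ref{def:MG}) and compute their self-equivalences (see Theorem \ref{thm:alg}). In Section \ref{sec:strong} we prove (ii) (see Theorem \ref{thm:criterion}) and deduce (i) (see Theorem \ref{thm:main}). Section \ref{sec:dim} contains the proof of (iii) (see Theorem \ref{thm:dim}) and the answer to Gromov's question (see Corollary \ref{cor:gromov}).

\section{Realizing algebraic groups by highly connected CDGA}\label{sec:real}

Our reference for rational homotopy theory is \cite{FHT}. We work over $\Q$ and write CDGA for commutative differential graded algebra. Minimal Sullivan algebras $(\Lambda V,d)$ are simply connected and of finite type, and we pass freely between them and rational spaces. Such an algebra is \emph{elliptic} if $V$ and $H^*(\Lambda V)$ are finite-dimensional. Its cohomology then satisfies Poincar\'e duality, with formal dimension
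\begin{equation}\label{eq:fd}
\sum_{|v|\text{ odd}}|v|-\sum_{|v|\text{ even}}(|v|-1),
\end{equation}
where $v$ runs over a homogeneous basis of $V$ \cite[\S\S32, 38]{FHT}. The \emph{degree} of an endomorphism is the scalar by which it acts on the fundamental class.

Let $G$ be a linear algebraic group over $\Q$. By a theorem of Gordeev and Popov \cite[Theorem 1]{GP}, $G$ is the automorphism group of a non-zero finite-dimensional $\Q$-algebra $E$, not necessarily associative. So $G(\Q)$ is the subgroup of $\GL(E)$ that fixes the multiplication tensor $\mu\in E^*\otimes E^*\otimes E$. This result takes the place of Frucht's theorem on graphs in \cite{CV1,CMeV}. Put
\[
W=\langle p_0,p_1,p_2\rangle\oplus E_1\oplus E_2\oplus F_1\oplus F_2,
\]
where the $E_i$ are copies of $E$ and the $F_j$ are copies of $E^*$. Then $n=\dim W\equiv3\pmod4$. The group $G$ acts on $W$, fixing the $p_i$, and the action is faithful and of determinant $1$. We regard $\mu$ as an element of $F_1\otimes F_2\otimes E_1\subset\Lambda^3W$ and consider nine non-zero $G$-invariant elements of the exterior algebra:
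\begin{itemize}
\item $\tau_1=p_1p_2$, $\tau_2=p_0p_2$ and $\tau_3=p_0p_1$;
\item $\tau_4,\dots,\tau_7$, the canonical elements of the four spaces $E_i\otimes F_j\subset\Lambda^2W$;
\item $\tau_8=\tau_1+\dots+\tau_7$ and $\tau_9=p_0\mu+\tau_1\tau_4$.
\end{itemize}

\begin{definition}\label{def:MG}
Let $b\geq3n+180$ be an integer with $b\equiv1\pmod4$. We define the minimal Sullivan algebra
\[
\M_b(G)=\big(\Lambda(x_1,x_2)\otimes\Lambda W\otimes\Lambda(y_1,\dots,y_9,z_1,z_2),d\big)
\]
by
\[
\begin{array}{ll}
|x_1|=18b,& dx_1=0,\\
|x_2|=18(b+1),& dx_2=0,\\
|w|=27b,& dw=0\quad(w\in W),\\
|y_\nu|=270b+18\nu-1,& dy_\nu=\tau_\nu x_1^{12-\nu}x_2^\nu\quad(1\leq\nu\leq8),\\
|y_9|=270b+161,& dy_9=\tau_9x_2^9,\\
|z_1|=18b(b+1)-1,& dz_1=x_1^{b+1}+\tau_1x_1^{b-2}+\Theta,\\
|z_2|=18b(b+1)-1,& dz_2=x_2^b+\Theta.
\end{array}
\]
Here $v$ is a generator of $\Lambda^nW$ and
\[
\Theta=v\,y_1\cdots y_9\,x_1^{(b-3n-180)/2}x_2^{(b-89)/2}.
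\]
\end{definition}

\begin{remark}
The element $\Theta$ has degree $18b(b+1)$, and it is a cocycle because $vW=0$. Hence $d^2=0$. Its role is to destroy the scaling automorphisms, an idea that goes back to \cite{AL}.
\end{remark}

\subsection*{Lemmas on the generators of $\M_b(G)$}

\begin{lemma}\label{lem:lines}
If $g\in\GL(W)$ preserves each of the lines $\Q\tau_\nu$, then $g=sh$ with $s\in\Q^\times$ and $h\in G(\Q)$.
\end{lemma}

\begin{proof}
The elements $\tau_1,\dots,\tau_7$ are independent and their sum is an eigenvector, so $g$ multiplies all of them by the same scalar $c$. For $\nu\leq7$, it preserves the smallest subspace $U\subset W$ with $\tau_\nu\in\Lambda^2U$. Intersecting these subspaces, we see that $g$ preserves each $\Q p_i$, $E_i$ and $F_j$. If $gp_i=s_ip_i$, then $s_is_j=c$ for $i\neq j$, so the $s_i$ have a common value $s$ and $c=s^2$.

Now $h=s^{-1}g$ fixes the $p_i$ and $\tau_4,\dots,\tau_7$. Therefore $h|_{F_j}$ is contragredient to $h|_{E_i}$ for all $i,j$, and $h$ is induced by a single element of $\GL(E)$. Finally, $h$ fixes $\tau_1\tau_4$ and preserves both $p_0F_1F_2E_1$ and $\Q\tau_9$. So it fixes $\mu$.
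\end{proof}

We assign the \emph{types} $(2,0)$, $(0,1)$, $(3,0)$ and $(30-2\nu,\nu)$ to $x_1$, $x_2$, the elements of $W$ and $y_\nu$, respectively, and extend them additively to monomials. A monomial of type $(i,j)$ that contains $l$ of the $y_\nu$ has degree
\begin{equation}\label{eq:type}
9\big(bi+(2b+2)j\big)-l,\qquad 0\leq l\leq9.
\end{equation}
Note that $dy_\nu$ has the same type as $y_\nu$, and that $\Theta$ has type $(b,(b+1)/2)$.

\begin{lemma}\label{lem:linear}
There is no non-zero decomposable element of $\M_b(G)$ in the degree of a generator.
\end{lemma}

\begin{proof}
Decomposable elements have degree at least $36b$, which disposes of $x_1$, $x_2$ and $W$. A decomposable monomial of degree $|y_\nu|$ or $|z_1|$ does not involve $z_1$ or $z_2$. By \eqref{eq:type}, read modulo $9$, it contains exactly one generator $y_\kappa$. Let $(i,j)$ be its type, so that $i,j>0$.

In degree $|y_\nu|$ we have $bi+(2b+2)j=30b+2\nu$. Hence $j\leq15$ and $j\equiv\nu\pmod b$, so $(i,j)=(30-2\nu,\nu)$. This forces $\kappa=\nu$, and the monomial is $y_\nu$ itself, a contradiction. In degree $|z_1|$ we have $bi+(2b+2)j=b(2b+2)$. Hence $b$ divides $j$, which is impossible with $i,j>0$.
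\end{proof}

\begin{lemma}\label{lem:elliptic}
The algebra $\M_b(G)$ is elliptic of formal dimension
\[
m=36b^2+(27n+2430)b+783\equiv2\pmod4,
\]
and $\omega=v\,y_1\cdots y_9\,x_1^bx_2^{b-1}$ represents its fundamental class.
\end{lemma}

\begin{proof}
Let $C$ be the subalgebra on the generators other than $z_1,z_2$, filtered by the number of odd factors. The leading terms of $dz_1$ and $dz_2$ are $x_1^{b+1}$ and $x_2^b$. So $C$ is a free $\Q[dz_1,dz_2]$-module on the monomials whose exponents in $x_1$ and $x_2$ are at most $b$ and $b-1$. Therefore $\M_b(G)\to C/(dz_1,dz_2)$ is a quasi-isomorphism onto a finite-dimensional algebra, and \eqref{eq:fd} gives the value of $m$. The cocycle $\omega$ has degree $m$ and spans the top degree of this quotient. Since $H^m\neq0$, it represents the fundamental class.
\end{proof}

\subsection*{Main theorem in Section \ref{sec:real}}
For $h\in G(\Q)$, let $f_h$ act as $h$ on $W$ and fix the other generators. Since $h$ fixes $v$ and the $\tau_\nu$, this is an automorphism of $\M_b(G)$, and it has degree $1$.

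\begin{theorem}\label{thm:alg}
Every endomorphism of $\M_b(G)$ either has degree $0$ or equals $f_h$ for a unique $h\in G(\Q)$. In particular, the $(18b-1)$-connected elliptic algebra $\M_b(G)$ satisfies
\[
\E(\M_b(G))\cong G(\Q).
\]
\end{theorem}

\begin{proof}
Let $f$ be an endomorphism. By Lemma \ref{lem:linear}, $f(x_i)=t_ix_i$ and $f(y_\nu)=c_\nu y_\nu$ for some scalars, $f$ restricts to an endomorphism $g$ of $W$, and $f$ preserves $\langle z_1,z_2\rangle$. Hence $f(\Theta)=u\Theta$, where
\[
u=\det(g)\,c_1\cdots c_9\,t_1^{(b-3n-180)/2}t_2^{(b-89)/2}.
\]
Both $f(dz_1)$ and $f(dz_2)$ lie in $\langle dz_1,dz_2\rangle$. The coefficients of $x_1^{b+1}$ and $x_2^b$ show that $f(dz_1)=t_1^{b+1}dz_1$ and $f(dz_2)=t_2^b\,dz_2$. That is,
\begin{equation}\label{eq:top}
u=t_1^{b+1}=t_2^b,\qquad t_1^{b-2}g(\tau_1)=t_1^{b+1}\tau_1.
\end{equation}

If $t_1=0$, then $f(\omega)=0$. Suppose that $t_1\neq0$. Then $u\neq0$, so $t_2$, $\det(g)$ and all the $c_\nu$ are non-zero. The equations $f(dy_\nu)=c_\nu\,dy_\nu$ show that $g$ preserves the lines $\Q\tau_\nu$. By Lemma \ref{lem:lines} we have $g=sh$ with $h\in G(\Q)$, and \eqref{eq:top} gives $s^2=t_1^3$. Setting $\lambda=s/t_1$, we get
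\[
t_1=\lambda^2,\qquad s=\lambda^3,\qquad c_\nu=\lambda^{30-2\nu}t_2^\nu,\qquad u=\lambda^bt_2^{(b+1)/2}.
\]
So \eqref{eq:top} yields
\[
\lambda^{2b+2}=t_2^b,\qquad\lambda^{b+2}=t_2^{(b+1)/2}.
\]
Raising the first equation to the power $(b+1)/2$ and the second to the power $b$, we obtain $\lambda^{(b+1)^2}=\lambda^{b(b+2)}$. Thus $\lambda=1$. Then $t_2^b=t_2^{b+1}=1$, so $t_2=1$ and $f=f_h$.

Homotopic endomorphisms of a minimal algebra agree on indecomposables. Therefore the $f_h$ are pairwise non-homotopic.
\end{proof}

\section{Strongly inflexible manifolds}\label{sec:strong}

In this section $M$ is a simply connected closed oriented manifold of dimension $m>0$. We denote by $B=(\Lambda V,d)$ its minimal model and by $\omega\in B^m$ a representative of the fundamental class. The finitely generated subalgebra $B'=\Lambda V^{\leq m}$ contains $\omega$, and $H^m(B')=H^m(B)$.

A \emph{derivation} with values in a differential graded module is a linear map $\eta$ of degree $0$ that commutes with the differentials and satisfies $\eta(aa')=\eta(a)a'+a\,\eta(a')$. When no module is mentioned, it is the algebra itself.

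\begin{definition}
The algebra $B$ is \emph{infinitesimally inflexible} if $\theta(\omega)$ is a coboundary for every derivation $\theta$ of $B$.
\end{definition}

We shall see that maps from any manifold to $M$ are captured by a finite-dimensional variety, on which this condition makes the degree locally constant. The argument is modelled on the rigidity of Chern--Simons invariants of flat connections. Poincar\'e duality enters through a module argument similar to the one that Milivojevi\'c, Stelzig and Zoller used for formality \cite{MSZ}.

\subsection*{Lemmas on derivations}

\begin{lemma}\label{lem:duality}
If $B$ is infinitesimally inflexible, then $\eta(\omega)$ is a coboundary for every derivation $\eta$ of $B'$ with values in any differential graded $B'$-module.
\end{lemma}

\begin{proof}
Let $\Omega=B\otimes\delta V$ be the module of K\"ahler differentials of $B$. Here $|\delta v|=|v|$, the map $\delta\colon B\to\Omega$ is the universal derivation, and the differential is determined by $d\delta=\delta d$. The module $\Omega$ is semifree.

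Choose a linear form $\int$ on $B$, supported in degree $m$, that vanishes on coboundaries and has $\int\omega=1$. By Poincar\'e duality, $a\mapsto\int(a\cdot{-})$ is a quasi-isomorphism of $B$-modules $B\to\Hom(B,\Q)$, of degree $-m$. Since $\Omega$ is semifree, the induced map
\[
\Hom_B(\Omega,B)\longrightarrow\Hom_B\big(\Omega,\Hom(B,\Q)\big)=\Hom(\Omega,\Q),\qquad s\longmapsto\textstyle\int\circ\,s,
\]
is a quasi-isomorphism \cite[Proposition 6.4]{FHT}. Thus every linear form on $H^m(\Omega)$ is induced by $\int\circ\,s$ for some morphism of differential modules $s\colon\Omega\to B$ of degree $0$. But $s\delta$ is a derivation of $B$, so $\int s\delta\omega=0$. It follows that $[\delta\omega]=0$ in $H^m(\Omega)$.

Write $\delta\omega=d\xi$. Having degree $m-1$, the element $\xi$ lies in $B'\otimes\delta V^{\leq m}$, the module of K\"ahler differentials of $B'$. We have $\eta=\bar\eta\delta$ for a morphism $\bar\eta$ of differential modules defined there, and so $\eta(\omega)=d\bar\eta(\xi)$.
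\end{proof}

\begin{lemma}\label{lem:finite}
Suppose that $B$ is infinitesimally inflexible, and let $C$ be a CDGA with finite-dimensional cohomology. Then the classes $[\varphi(\omega)]\in H^m(C)$, for all morphisms $\varphi\colon B'\to C$, form a finite set.
\end{lemma}

\begin{proof}
We first find a finite-dimensional graded subspace $S\subset C$ such that every $\varphi$ is homotopic to a morphism sending $V^{\leq m}$ into $S$. Order a basis $v_1,v_2,\dots$ of $V^{\leq m}$ by degree. Choose a graded linear section $\sigma\colon dC\to C$ of $d$, and a finite-dimensional graded space $\mathcal H$ of cocycles that maps onto $H^*(C)$. We claim that, up to homotopy,
\begin{equation}\label{eq:normal}
\varphi(v_i)\in\sigma\varphi(dv_i)+\mathcal H\qquad\text{for all }i.
\end{equation}
Assume this for the indices below $i$, and write the cocycle $\varphi(v_i)-\sigma\varphi(dv_i)$ as $h+da$ with $h\in\mathcal H$. Define a homotopy $\Lambda(v_1,\dots,v_i)\to C\otimes\Lambda(t,dt)$ that is constant on $v_1,\dots,v_{i-1}$ and sends $v_i$ to $\varphi(v_i)-d(ta)$. By the homotopy extension property it extends to a homotopy on $B'$ starting at $\varphi$, whose other end satisfies \eqref{eq:normal} up to the index $i$. This proves the claim. Since $dv_i$ is a fixed polynomial in the earlier generators, \eqref{eq:normal} confines each $\varphi(v_i)$, by induction, to a finite-dimensional space independent of $\varphi$. This gives $S$.

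The graded linear maps $V^{\leq m}\to S$ that define CDGA morphisms are the solutions of finitely many polynomial equations. Let $R$ be the finitely generated $\Q$-algebra presented by these equations, and $\Phi\colon B'\to C\otimes R$ the tautological morphism. Write $[\Phi(\omega)]=\sum e_i\otimes r_i$, where the $e_i$ form a basis of $H^m(C)$. We must show that each $r_i$ takes finitely many values under homomorphisms $R\to\Q$.

Let $\partial\colon R\to\Omega_{R/\Q}$ be the universal derivation of $R$. Then $(1\otimes\partial)\Phi$ is a derivation of $B'$ with values in $C\otimes\Omega_{R/\Q}$, which is a $B'$-module through $\Phi$. Lemma \ref{lem:duality} gives $\partial r_i=0$. As the characteristic is zero, the image of $r_i$ in the fraction field of $R/\mathfrak p$ is algebraic over $\Q$ for every minimal prime $\mathfrak p$. There are finitely many such primes, and every homomorphism $R\to\Q$ vanishes on one of them. The lemma follows.
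\end{proof}

For the converse we recall the Sullivan--Wilkerson theorem \cite[Theorems 6.1 and 10.3]{Su}, \cite{Wi}. If $Y$ is a finite simply connected complex, then $\E(Y_\Q)$ is the group of rational points of a linear algebraic group acting algebraically on $H^*(Y;\Q)$, and the image of $\E(Y)$ in it is an arithmetic subgroup. The square-zero extension used below is akin to the dot algebras of \cite{CMuV}.

\begin{lemma}\label{lem:converse}
If $M$ is strongly inflexible, then $B$ is infinitesimally inflexible.
\end{lemma}

\begin{proof}
Suppose that a derivation $\theta$ satisfies $[\theta\omega]=c[\omega]$ with $c\neq0$. Let $\varepsilon$ have degree $0$, with $\varepsilon^2=0$ and $d\varepsilon=0$. The CDGA $C=B\oplus\varepsilon B^{>0}$ is simply connected, has finite-dimensional cohomology, and has the automorphism
\[
u(a+\varepsilon a')=a+\varepsilon(a'+\theta a),\qquad(u-1)^2=0.
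\]

Realize the inclusion $B\to C$ by a map of rational spaces $Z\to M_\Q$, and let $P$ be its homotopy pullback along $M\to M_\Q$. The inclusion has a retraction, so $\pi_2(Z)\to\pi_2(M_\Q)$ is onto. Hence $P$ is simply connected, and $P\to Z$ is a rational equivalence. Attaching one cell for each element of a basis of the reduced rational homology, we obtain a finite simply connected complex $Y$ and a rational equivalence $Y\to P$. The resulting map $p\colon Y\to M$ is modelled by $B\to C$.

A surjective morphism of algebraic groups over $\Q$ takes arithmetic subgroups to arithmetic subgroups \cite[\S8]{Bo1}. So the image of $\E(Y)$ in $\GL(H^*(Y;\Q))$ is an arithmetic subgroup of an algebraic group that contains $u^*$ as a unipotent rational point. It therefore contains a power $(u^*)^q$ with $q\geq1$, induced by some $h\colon Y\to Y$. For $j\geq0$ we get
\[
(p\,h^j)^*[\omega]=[\omega]+jqc\,[\varepsilon\omega].
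\]
Since $[\varepsilon\omega]\neq0$, Thom's theorem \cite{Th} provides a closed connected oriented $m$-manifold $N$ and a map $f\colon N\to Y$ with $f^*[\varepsilon\omega]\neq0$. The degrees of the maps $p\,h^jf\colon N\to M$ are unbounded.
\end{proof}

\subsection*{Main theorems in Section \ref{sec:strong}}
A \emph{finite functorial seminorm} in degree $m$ assigns to every space $X$ a real-valued seminorm on $H_m(X;\R)$, in such a way that continuous maps do not increase it.

\begin{theorem}\label{thm:criterion}
For a simply connected closed oriented manifold $M$ of dimension $m>0$, the following are equivalent:
\begin{enumerate}
\item $M$ is strongly inflexible;
\item every self-map of $M_\Q$ has degree $0$ or $\pm1$;
\item the minimal model of $M$ is infinitesimally inflexible;
\item for every finite complex $K$, the set $\{g^*[\omega]\mid g\colon K\to M_\Q\}$ is finite;
\item some finite functorial seminorm is non-zero on $[M]$.
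\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{lem:converse} is (1)$\Rightarrow$(3). Lemma \ref{lem:finite}, applied to the polynomial forms $A_{PL}(K)$, gives (3)$\Rightarrow$(4).

Assume (4). For a space $X$ and $\alpha\in H_m(X;\R)$, set
\[
\|\alpha\|=\sup\big\{|\langle g^*[\omega],\alpha\rangle|\ \big|\ g\colon X\to M\big\}.
\]
This is a functorial seminorm with $\|[M]\|>0$. It is finite because $\alpha$ is the image of a class on a finite complex. So (5) holds. In turn (5) implies (1), since $|\deg f|\cdot\|[M]\|\leq\|[N]\|$ for every $f\colon N\to M$.

Taking $K\simeq M$ in (4), we see that the degrees of the self-maps of $M_\Q$ form a finite multiplicative subset of $\Q$. This gives (4)$\Rightarrow$(2).

It remains to prove (2)$\Rightarrow$(3). The linear algebraic group $\Aut(B')$ acts on the line $H^m(B')$ by a character $\chi$, and its Lie algebra consists of the derivations of $B'$. If (3) fails, then $d\chi\neq0$, so $\chi$ is not constant on the identity component. The rational points of this component are Zariski dense \cite[Corollary 18.3]{Bo2}, so $\chi$ takes infinitely many values on them. Every automorphism of $B'$ extends to an endomorphism of $B$, because $H^{>m}(B)=0$. Hence (2) fails.
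\end{proof}

Recall that a manifold is \emph{strongly chiral} if it has no self-map of degree $-1$.

\begin{theorem}\label{thm:main}
For a group $\Gamma$, the following are equivalent:
\begin{enumerate}
\item $\Gamma\cong\E(X_\Q)$ for some finite simply connected complex $X$;
\item $\Gamma\cong G(\Q)$ for some linear algebraic group $G$ over $\Q$;
\item for every $k\geq1$, there are infinitely many rational homotopy types of $k$-connected closed smooth manifolds $M$ that are rationally elliptic, strongly inflexible and strongly chiral, and satisfy $\E(M_\Q)\cong\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (3)$\Rightarrow$(1) is clear, and (1)$\Rightarrow$(2) is the Sullivan--Wilkerson theorem. Assume (2). Lambrechts and Stanley proved that a $k$-connected rational space with Poincar\'e duality, in a dimension $m\geq5$ not divisible by $4$, is the rationalization of a $k$-connected closed smooth manifold \cite[Proposition A.1]{CMeV}. By Lemma \ref{lem:elliptic}, this applies to $\M_b(G)$ for every $b$ as in Definition \ref{def:MG} with $18b>k$. The resulting manifolds $M$ have pairwise different dimensions. By Theorem \ref{thm:alg}, $\E(M_\Q)\cong G(\Q)$ and all self-maps of $M_\Q$ have degree $0$ or $1$. So $M$ is strongly chiral, and it is strongly inflexible by Theorem \ref{thm:criterion}.
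\end{proof}

The rationalization in Theorem \ref{thm:criterion}(2) cannot be omitted.

\begin{corollary}
There are inflexible manifolds of arbitrarily high connectivity that are not strongly inflexible.
\end{corollary}

\begin{proof}
Let $G$ be the multiplicative group, and let $w\in E_1$ be an eigenvector with non-trivial character $\chi$. Adjoin to $\M_b(G)$ a generator $z_3$ of degree $|z_1|$ with $dz_3=p_0w\,x_1^{b-2}$. The new algebra is elliptic of odd formal dimension, with fundamental class $[\omega z_3]$. So it is the model of an $(18b-1)$-connected manifold $M$.

Lemma \ref{lem:linear} still holds, and so do the equations $u=t_1^{b+1}=t_2^b$ in the proof of Theorem \ref{thm:alg}. If $t_1\neq0$, then $g$ preserves $\Q\tau_1$, so $f(dz_1)$ and $f(dz_2)$ do not involve $dz_3$ and that proof goes through. Hence the endomorphisms of non-zero degree are the $f_h$, extended by $z_3\mapsto\chi(h)z_3$. Their degrees $\chi(h)$ are unbounded, so $M$ is not strongly inflexible. If $f_h$ comes from a self-map of $M$, then $h$ maps a lattice in $W=H^{27b}(M;\Q)$ into itself and has determinant $1$. Its rational eigenvalue $\chi(h)$ is then $\pm1$.
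\end{proof}

\begin{remark}\label{rem:conflict}
By Theorem \ref{thm:criterion}, the inflexible algebras of \cite{AL,CV1,CMeV,CL} are models of strongly inflexible manifolds, contrary to what is stated in \cite{CMuV}. The argument there rests on a morphism $\psi\colon B\to C$, to a CDGA with positive weights, for which $[\psi(\omega)]$ is claimed to be non-zero. Lemma \ref{lem:duality} alone shows that no such morphism exists when $B$ is infinitesimally inflexible. Indeed, multiplication by the weight is a derivation $\theta$ of $C$ that is invertible on $H^m(C)$. The composite $\theta\psi$ is a derivation of $B$ with values in $C$, so $[\theta\psi(\omega)]=0$, and hence $[\psi(\omega)]=0$.

For the algebra of \cite[Example 5.1]{AL} the hypothesis is easily checked by hand. A derivation multiplies the two even generators $x_1,x_2$ by scalars $a_1,a_2$, and the differential of the top generator forces $15a_1=12a_2=9a_1+5a_2$. Thus $a_1=a_2=0$, and the derivation kills $\omega=x_1^{26}$.
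\end{remark}

\section{Inflexible manifolds of the lowest dimension}\label{sec:dim}

Fix $m\geq8$ and write $m=4q+r$ with $0\leq r\leq3$. Put $I=\{q,\dots,2q-1\}$. An \emph{ordinary pattern} is a non-decreasing sequence of elements of $I$ with sum $m$; it has at least three terms. Every integer $\geq q$ is a sum of elements of $I$. So we can also fix one \emph{special pattern}, a sequence $(q,q,q,\dots)$ in $I$ with at least four terms and with sum $m+1$. Ordinary patterns will correspond to cup products, and the special one to a Massey product.

Label the positions $j$ of all the patterns $T$ by pairwise distinct powers of two $\kappa(T,j)$, and choose an integer $p$ greater than twice every label. Take generators $u_{i,s}$ of degree $i$, for $i\in I$ and $s\in\Z/p$. For a pattern $T=(i_1,i_2,\dots)$ and $s\in\Z/p$, the \emph{block} $(T,s)$ is the sequence of distinct generators $u_{i_j,\,s+\kappa(T,j)}$.

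Two different blocks have at most one generator in common. Indeed, two common generators give a congruence $\kappa(T,j)-\kappa(T,l)\equiv\kappa(T',j')-\kappa(T',l')\pmod p$ with $j\neq l$, which must be an equality. A non-zero difference of two powers of two determines both of them, so the blocks coincide.

\begin{definition}
Denote by $a_s,b_s,c_s$ the first three generators of the special block with index $s$, and by $e_s$ the product of the remaining ones. We define
\[
A_m=\big(\Lambda(u_{i,s},y_s,y'_s\mid i\in I,\ s\in\Z/p),d\big),
\]
where $|y_s|=|y'_s|=2q-1$ and
\[
du_{i,s}=0,\qquad dy_s=a_sb_s,\qquad dy'_s=b_sc_s.
\]
The \emph{distinguished monomial} of an ordinary block is the product of its generators, and that of a special block is $y_sc_se_s$. Let $\ell$ be the linear form on the degree $m$ part of $A_m$ that takes the value $1$ on the distinguished monomials and vanishes on the rest of the monomial basis.
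\end{definition}

\begin{remark}\label{rem:blocks}
A distinguished monomial that is divisible by two generators of a block is the distinguished monomial of that block. In particular, none is divisible by $a_sb_s$ or $b_sc_s$. So $\ell$ vanishes on coboundaries and defines a non-zero linear form on $H^m(A_m)$.
\end{remark}

\subsection*{Lemmas on the algebras $A_m$}

\begin{lemma}\label{lem:patterns}
If $v\colon I\to\Q$ satisfies $\sum_jv(i_j)=0$ for every ordinary pattern $(i_j)$, then $v=0$.
\end{lemma}

\begin{proof}
Suppose first that $r\leq q-2$. For $q\leq i\leq2q-2$, the triples $(q+r+1,i,3q-1-i)$ and $(q+r,i+1,3q-1-i)$ are, up to order, ordinary patterns. Comparing them shows that $v(i+1)-v(i)$ is independent of $i$, so $v(i)=\alpha+\beta i$. These triples now give $3\alpha+\beta m=0$, and the pattern $(q,q,q,q+r)$ gives $4\alpha+\beta m=0$. Hence $v=0$.

In the six remaining cases, the patterns listed below already force $v=0$.
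\[
\begin{array}{|c|l|}
\hline
m&\text{patterns}\\
\hline
9&(3,3,3),\ (2,2,2,3)\\
10&(2,2,2,2,2),\ (2,2,3,3)\\
11&(2,2,2,2,3),\ (2,3,3,3)\\
14&(4,5,5),\ (3,3,3,5),\ (3,3,4,4)\\
15&(5,5,5),\ (3,3,3,3,3),\ (3,4,4,4)\\
19&(5,7,7),\ (6,6,7),\ (4,4,4,7),\ (4,5,5,5)\\
\hline
\end{array}
\]
\end{proof}

\begin{lemma}\label{lem:noscale}
Let $\theta$ be a derivation of $A_m$ and let $\lambda\in\Q$. If $\ell\theta=\lambda\ell$ on $H^m(A_m)$, then $\lambda=0$.
\end{lemma}

\begin{proof}
Decomposable elements have degree at least $2q$, so $\theta$ sends generators to linear combinations of generators. For a generator $x$, let $w(x)$ be the coefficient of $x$ in $\theta(x)$. We claim that
\begin{equation}\label{eq:block}
\sum_{x\in F}w(x)=\lambda\qquad\text{for every block }F.
\end{equation}

Let $F$ be ordinary, and apply $\theta$ to its distinguished monomial, which is a cocycle. Each resulting monomial retains at least two generators of $F$. By Remark \ref{rem:blocks}, only the diagonal terms contribute to $\ell$, and \eqref{eq:block} follows.

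Let $F$ be the special block with index $s$, and consider the cocycle
\[
\xi=\big(y_sc_s-(-1)^qa_sy'_s\big)e_s,\qquad\ell(\xi)=1.
\]
A monomial in $\theta(y_sc_se_s)$ retains either $y_s$ or two generators of $F$, so the only distinguished one is $y_sc_se_s$. A monomial in $\theta(a_sy'_se_s)$ retains either $y'_s$, or $a_s$ and a second generator of $F$, so it is never distinguished. Hence $\lambda=\ell(\theta\xi)$ is the sum of $w$ over the factors of $y_sc_se_s$. Comparing the coefficients of $a_sb_s$ in $d\theta(y_s)=\theta(a_sb_s)$ gives $w(y_s)=w(a_s)+w(b_s)$. This proves \eqref{eq:block}.

Now let $w_i$ be the average of $w(u_{i,s})$ over $s\in\Z/p$. Averaging \eqref{eq:block}, we get $\sum_jw_{i_j}=\lambda$ for every pattern $(i_j)$. Lemma \ref{lem:patterns}, applied to $v(i)=w_i-i\lambda/m$, shows that $w_i=i\lambda/m$. The special pattern then gives $(m+1)\lambda/m=\lambda$, so $\lambda=0$.
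\end{proof}

\subsection*{Main theorem in Section \ref{sec:dim}}
A space has \emph{positive weights} if its minimal model has a second grading, preserved by the differential, in which the generators have positive weights. A simply connected closed manifold with positive weights has self-maps of arbitrarily large degree \cite[Corollary 4.1]{Ma}; see also \cite{BMSS}.

\begin{theorem}\label{thm:dim}
Let $k\geq1$.
\begin{enumerate}
\item For every $m\geq4k+4$, there is a $k$-connected, strongly inflexible, closed smooth $m$-manifold.
\item Every $k$-connected closed manifold of dimension $0<m\leq4k+3$ has positive weights, and so it is not inflexible.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We have $q=\lfloor m/4\rfloor\geq k+1$. Let $X$ be the homotopy fibre of the map between products of integral Eilenberg--MacLane spaces that classifies the products $a_sb_s$ and $b_sc_s$. It is $(q-1)$-connected and of finite type, with minimal model $A_m$. We regard $\ell$ as an element of $H_m(X;\Q)$. Framed bordism and homology agree rationally, so a non-zero multiple of $\ell$ is represented by a map $g\colon M\to X$ from a closed stably framed manifold. By surgery below the middle dimension \cite[\S3]{Kr}, we may assume that $g$ is $\lfloor m/2\rfloor$-connected. Then $g$ is an isomorphism on $\pi_i$ for $i<2q$, and in particular $M$ is $k$-connected.

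A model of $g$ thus identifies $A_m$ with the subalgebra $\Lambda V^{<2q}$ of the minimal model $B$ of $M$. Let $\theta$ be a derivation of $B$, acting on $H^m(B)$ by the scalar $\lambda$. For degree reasons $\theta$ preserves $A_m$. Evaluation on $[M]$ restricts on $H^m(A_m)$ to a non-zero multiple of $\ell$, so $\ell\theta=\lambda\ell$. Lemma \ref{lem:noscale} gives $\lambda=0$, and $M$ is strongly inflexible by Theorem \ref{thm:criterion}.

(2) If $m\leq4k+2$, the manifold is formal \cite{Mi}, and formal spaces have positive weights. Let $m=4k+3$. The minimal Quillen model has generators in degrees $k,\dots,3k+1$, together with a top generator $\zeta$ of degree $4k+2$. Call a generator other than $\zeta$ \emph{low} if its degree is at most $2k$, and \emph{high} otherwise. For degree reasons, low generators are cycles, the boundary of a high generator involves only low ones, and each bracket in $\partial\zeta$ contains at most one high generator. By Poincar\'e duality,
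\[
\partial\zeta=\sum_i[x_i,x_i^*]+Q_1+Q_0,
\]
where the $x_i$ and the $x_i^*$ are bases of the low and the high generators. Here $Q_1$ and $Q_0$ are sums of brackets of length at least $3$ that contain one high generator and no high generator, respectively.

We remove $Q_0$ by a change of generators, as in \cite{St}. Write the shortest part of $Q_0$ as $\sum_i[x_i,P_i]$, with each $P_i$ a decomposable element in the low generators, and replace $x_i^*$ by $x_i^*+P_i$. This leaves the boundaries of the high generators unchanged and increases the least length of a bracket in $Q_0$. After finitely many steps $Q_0=0$.

Now give a low generator $x$ the weight $|x|$, a high generator $x$ the weight $|x|-1$, and $\zeta$ the weight $4k$. These weights are positive and preserved by $\partial$. They pass to the cochain algebra of the Quillen model, and from there to its minimal Sullivan model.
\end{proof}

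We can now answer the finite case of Gromov's question, as formulated in \cite[Question 1.1(2)]{CL}.

\begin{corollary}\label{cor:gromov}
Let $m\geq1$. There is a finite functorial seminorm in degree $m$ that is non-zero on some homology class of a simply connected space if and only if $m\geq8$.
\end{corollary}

\begin{proof}
For $m\geq8$, combine Theorems \ref{thm:dim}(1) and \ref{thm:criterion}. Crowley and L\"oh proved that there is no such seminorm for $m\leq6$, and that for $m\geq4$ its existence implies that of a simply connected strongly inflexible $m$-manifold \cite[Theorem 1.3 and Proposition 1.5]{CL}. Theorem \ref{thm:dim}(2) therefore excludes $m=7$.
\end{proof}

\begin{thebibliography}{BMSS}

\bibitem[AL]{AL} M. Arkowitz and G. Lupton, \emph{Rational obstruction theory and rational homotopy sets}, Math. Z. \textbf{235} (2000), 525--539.

\bibitem[BLY]{BLY} Y. Bai, X. Liu and C. Yang, \emph{Realization of permutation modules as homology of CW-complexes}, arXiv:2610.04516.

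\bibitem[Be]{Be} M. Benkhalifa, \emph{Every group is the group of self homotopy equivalences of finite dimensional CW-complex}, arXiv:2110.13888.

\bibitem[BMSS]{BMSS} R. Body, M. Mimura, H. Shiga and D. Sullivan, \emph{$p$-universal spaces and rational homotopy types}, Comment. Math. Helv. \textbf{73} (1998), 427--442.

\bibitem[Bo1]{Bo1} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem[Bo2]{Bo2} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Grad. Texts in Math. 126, Springer, 1991.

\bibitem[CMeV]{CMeV} C. Costoya, D. M\'endez and A. Viruel, \emph{Homotopically rigid Sullivan algebras and their applications}, with an appendix by P. Lambrechts and D. Stanley, arXiv:1701.03705.

\bibitem[CMuV]{CMuV} C. Costoya, V. Mu\~noz and A. Viruel, \emph{On strongly inflexible manifolds}, Int. Math. Res. Not., article rnac064; arXiv:2101.01961.

\bibitem[CV1]{CV1} C. Costoya and A. Viruel, \emph{Every finite group is the group of self-homotopy equivalences of an elliptic space}, Acta Math. \textbf{213} (2014), 49--62.

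\bibitem[CV2]{CV2} C. Costoya and A. Viruel, \emph{On the realizability of group actions}, Adv. Math. \textbf{336} (2018), 299--315.

\bibitem[CL]{CL} D. Crowley and C. L\"oh, \emph{Functorial seminorms on singular homology and (in)flexible manifolds}, Algebr. Geom. Topol. \textbf{15} (2015), 1453--1499; arXiv:1103.4139.

\bibitem[FHT]{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Rational homotopy theory}, Grad. Texts in Math. 205, Springer, 2001.

\bibitem[GP]{GP} N. L. Gordeev and V. L. Popov, \emph{Automorphism groups of finite dimensional simple algebras}, Ann. of Math. (2) \textbf{158} (2003), 1041--1065.

\bibitem[Gr]{Gr} M. Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Progr. Math. 152, Birkh\"auser, 1999.

\bibitem[Ka]{Ka} D. W. Kahn, \emph{Realization problems for the group of homotopy classes of self-equivalences}, Math. Ann. \textbf{220} (1976), 37--46.

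\bibitem[Kr]{Kr} M. Kreck, \emph{Surgery and duality}, Ann. of Math. (2) \textbf{149} (1999), 707--754.

\bibitem[Ma]{Ma} F. Manin, \emph{Positive weights and self-maps}, Proc. Amer. Math. Soc. \textbf{150} (2022); arXiv:2108.02173.

\bibitem[MSZ]{MSZ} A. Milivojevi\'c, J. Stelzig and L. Zoller, \emph{Formality is preserved under domination}, arXiv:2306.12364.

\bibitem[Mi]{Mi} T. J. Miller, \emph{On the formality of $(k-1)$-connected compact manifolds of dimension less than or equal to $4k-2$}, Illinois J. Math. \textbf{23} (1979), 253--258.

\bibitem[St]{St} J. Stasheff, \emph{Rational Poincar\'e duality spaces}, Illinois J. Math. \textbf{27} (1983), 104--109.

\bibitem[Su]{Su} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES \textbf{47} (1977), 269--331.

\bibitem[Th]{Th} R. Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. \textbf{28} (1954), 17--86.

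\bibitem[Wi]{Wi} C. Wilkerson, \emph{Applications of minimal simplicial groups}, Topology \textbf{15} (1976), 111--130.

\end{thebibliography}

\end{document}
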